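\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\FF}{\mathbb F}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\one}{\mathbf 1}
\newcommand{\fsl}{\mathfrak{sl}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\im}{im}

\begin{document}

\title[The quantum exceptional series]{Prescribed $\fsl_3$ Decompositions and the\\ Nonexistence of the Quantum Exceptional Series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Morrison, Snyder and Thurston found a two-parameter skein relation which specializes to the adjoint module of every exceptional quantum group, and conjectured that it is consistent for generic parameters. We disprove this conjecture. We show that a ribbon category satisfying the relation can be enlarged so that its generator decomposes as an exceptional Lie algebra does under $\fsl_3$. The cross product of this decomposition survives two further restrictions, and forces an idempotent of nonzero trace to vanish.
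\end{abstract}

\maketitle

\section{Introduction}

The natural module of $U_q(\mathfrak{gl}_n)$ is the sum of a highest weight line and the natural module of $U_q(\mathfrak{gl}_{n-1})$. Its $R$-matrix is triangular for this decomposition, and one diagonal block is the $R$-matrix of the smaller algebra. Both satisfy the HOMFLY-PT skein relation, which stays consistent when $q$ and $q^n$ are replaced by independent variables. The Kauffman relation does the same for the orthogonal and symplectic algebras.

Deligne \cite{D96} proposed that the exceptional Lie algebras also belong to a continuous family (see also \cite{Cv,V}). Its quantization would be a third two-variable knot polynomial. Morrison, Snyder and Thurston \cite{MST} found the skein relation for this polynomial, a deformation of the Jacobi identity depending on two parameters $v,w$. Their \emph{quantum consistency conjecture} says that the relation imposes no algebraic condition on $v$ and $w$. The evidence for such a family includes the quantum dimensions of Tuba and Wenzl \cite{TW}, the calculations with diagrams and links in \cite{MST}, the uniform $R$-matrix of \cite{WZ}, and Westbury's study of the fifth tensor power \cite{W2}.

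We test the conjecture against a decomposition which the exceptional algebras share.

\begin{example}
Benkart and Elduque \cite{BE} describe the multiplication in Lie algebras such as
\begin{equation}\label{eq:BE}
\mathcal L=\fsl_3\oplus(V\otimes B)\oplus(V^*\otimes C)\oplus\mathfrak s,\qquad \dim V=3,
\end{equation}
by maps between the multiplicity spaces. The feature special to $\fsl_3$ is a cross product $B\times B\to C$. One can reach $B$ in two steps. The highest root of $\fsl_3$ grades $\mathcal L$, with a line on top and a space $W$ next to it. In turn $W=\FF\oplus B\oplus C\oplus\FF$. For $\mathsf E_8$ we may go on, each time splitting off a highest weight line and keeping the next piece:
\[
\begin{array}{|c||c|c|c|c|c|}\hline
\text{algebra}&\mathsf E_8&\mathsf E_7&\mathsf E_6&\mathsf D_5&\mathsf A_4\\\hline
\text{module}&\mathcal L&W&B&S&U\\\hline
\text{dimension}&248&56&27&16&10\\\hline
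\end{array}
\]
At each step, a cross product maps the tensor square of the piece we keep onto the piece after it.\qed
\end{example}

The closest earlier negative results concern smaller series in symmetric categories. Computer calculations of Thurston \cite{T} and, recently, Westbury \cite{W1} show that the proposed families through $\mathsf F_4$ and $\mathsf E_6$ have only finitely many points. A result about symmetric categories does not by itself decide the quantum question. An invariant with values in $\QQ(v,w)$ could have poles of unbounded order at $v=w=1$, and then it would have no classical limit.

In this paper we carry out the four steps of the example in an arbitrary ribbon category satisfying the relation of \cite{MST}, and arrive at a contradiction when $v,w$ are algebraically independent (Theorem \ref{th:main}). Thus the quantum consistency conjecture is false, and the admissible parameters lie on a single plane algebraic curve, possibly reducible (Corollary \ref{co:main}). We assume neither semisimplicity nor finite-dimensional morphism spaces, and no computer calculation is used.

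Besides the decomposition \eqref{eq:BE} and its cross product, we borrow several ideas. The descent through smaller series is studied for the actual groups by Deligne and Gross \cite{DG}. Enlarging a symmetric category in order to split off a line is a device of Deligne \cite{D90}. Our braided version uses modules over a commutative algebra in the Drinfeld center \cite{S}, and resembles the parabolic boundary conditions of \cite{JLSS}. The projectors of Section 2 follow the pattern of Wenzl's recursion \cite{We}, and their traces deform dimension formulas of Landsberg and Manivel \cite{LM}.

\section{Exceptional objects and their Cartan powers}

Throughout, $\FF$ is a field of characteristic $0$ and, unless we say otherwise, $t,s\in\FF$ are algebraically independent over $\QQ$. The letter $\cC$ denotes a nonzero $\FF$-linear, additive, idempotent complete, braided pivotal category, with braiding $c$. We write $\tr$ for the right partial trace over the last tensor factor, and $\dim$ for the right dimension.

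For an object $P$ put $\sigma=c_{P,P}$. If $f\in\End(P\otimes P)$, then $f_i$ is $f$ acting on factors $i,i+1$ of a tensor power, so that
\[
\sigma_1\sigma_2f_1=f_2\sigma_1\sigma_2,\qquad \sigma_2\sigma_1f_2=f_1\sigma_2\sigma_1 .
\]
When $\sigma$ satisfies a polynomial with simple roots, $p^\mu$ is its spectral idempotent for the root $\mu$. We set $R(x)=(x-t)(x+1)$ and $R=R(\sigma)$.

\begin{lemma}\label{le:schur}
Suppose that no two of these roots have sum zero. Then $\gamma\cdot\dim P=\tr(\gamma)\,1_P$ for all $\gamma\in\End(P)$.
\end{lemma}

\begin{proof}
The morphism $\gamma\otimes1-1\otimes\gamma$ anticommutes with $\sigma$, so it vanishes. Take its partial trace.
\end{proof}

Put $z=ts$, $\lambda=-z^3$, $\Phi=1-z+z^2$, and
\begin{gather*}
d_X=-\frac{(1+z^2)(1-tz^5)(1-sz^5)}{z^6(1-t)(1-s)},\qquad
\beta=-\frac{(1-z^3)(z^3+t)(z^3+s)}{z^4\Phi},\\
y=-\frac{z^2(1-t)(1-s)}{\Phi},\qquad b=\frac{(1-z)y}{z^2},\qquad \eta=t-t^{-1}-b .
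\end{gather*}
Let $X$ be a symmetrically self-dual object of a ribbon category, with duality maps $\cup,\cap$ and a rotation-invariant trivalent vertex. We read the vertex as $\Delta\colon X\to X\otimes X$ or as $m\colon X\otimes X\to X$, and write
\[
E=\cup\cap,\qquad I=\Delta m,\qquad H=(1\otimes m)(\Delta\otimes1)=(m\otimes1)(1\otimes\Delta).
\]
We call $X$ \emph{exceptional} if
\begin{gather}
\cap\cup=d_X,\quad m\Delta=\beta,\quad m\cup=0,\quad \sigma\cup=z^6\cup,\quad\sigma\Delta=\lambda\Delta,\label{eq:basic}\\
\sigma H-zH+z^2I=y(\sigma+z^{-2}+z^2E).\label{eq:jacobi}
\end{gather}
Up to mirror image and a rescaling of the vertex, these are the relations of \cite{MST}, with $t=w^2$ and $z=v^2$. We use two facts from that paper. First, the relations hold for the adjoint module of $U_q(\mathsf E_8)$, with $t=q^2$ and $s=q^{-12}$. Second, they imply the crossing change relation
\begin{equation}\label{eq:cross}
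\sigma-\sigma^{-1}=H-I+b(1-E).
\end{equation}

On the complement of the orthogonal idempotents $I/\beta$ and $E/d_X$, substituting \eqref{eq:cross} in \eqref{eq:jacobi} gives $(\sigma-t)(\sigma+1)(\sigma-s)=0$. So $\sigma$ has roots $t,-1,s,\lambda,z^6$, with $p^\lambda=I/\beta$ and $p^{z^6}=E/d_X$. The algebra $\FF[\sigma]$ contains $H$. It is spanned by $1,\sigma^{\pm1},I,E$, whose partial traces are $d_X,z^{\mp6},\beta,1$.

Two simpler kinds of object will come from $X$. For both, we require that every element of $\FF[\sigma]$ have partial trace in $\FF1_P$, that $d=\dim P$ and $\alpha=\tr\sigma$ be nonzero, and that
\begin{equation}\label{eq:K}
p^t_1\,\Theta_2\,p^s_1=0=p^s_1\,\Theta_2\,p^t_1
\end{equation}
for the element $\Theta$ given below.
\begin{itemize}
\item $P$ is \emph{cubic} with parameters $(t,s)$ if $\sigma$ has roots $t,-1,s$ and $\Theta=\sigma-\sigma^{-1}$. This notion is symmetric in $t$ and $s$.
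\item $P$ is \emph{quartic} with parameters $(t,s)$ if $\sigma$ has roots $t,-1,s$ and $\xi=-ts^3$, and
\[
\Theta=\sigma-\sigma^{-1}+\frac{(t-1)d}{\xi\alpha}\,p^\xi .
\]
Here we also require that $L=\im p^\xi$ be invertible, that $P\cong L\otimes P^*$, and that $c_{L,P}c_{P,L}=t$.
\end{itemize}
An object of any of the three kinds is \emph{admissible}. We put $n=2,3,4$ according as it is cubic, quartic or exceptional. For exceptional objects we also write $\alpha=\tr\sigma=z^{-6}$.

\begin{lemma}\label{le:phi}
Let $X$ be exceptional, and put $\varphi=p^t_1(1\otimes\Delta)$ and $\varphi^*=(1\otimes m)p^t_1$. Then
\[
\varphi p^s=0,\qquad \varphi\cup=0,\qquad \varphi\Delta=\eta\,p^t_1(1\otimes\cup),
\]
and the reversed identities hold for $\varphi^*$. Moreover \eqref{eq:K} holds with $\Theta=H+b=\sigma-\sigma^{-1}+I+bE$.
\end{lemma}

\begin{proof}
By \eqref{eq:cross}, $H$ acts on $\im p^\mu$ as $\mu-\mu^{-1}-b$ for $\mu=t,s$. The last two identities therefore follow from $(1\otimes\Delta)\cup=(\Delta\otimes1)\cup$ and $(1\otimes\Delta)\Delta=H_1(1\otimes\cup)$. Isotopies also give
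\begin{gather*}
p^t_1\sigma_2^{\pm1}(\Delta\otimes1)=t^{\mp1}\varphi\sigma^{\pm1},\qquad H_2(\Delta\otimes1)=H_1(1\otimes\Delta),\\
I_2(\Delta\otimes1)=(1\otimes\Delta)H,\qquad E_2(\Delta\otimes1)=(1\otimes\cup)m .
\end{gather*}
Insert \eqref{eq:cross}, acting on factors $2,3$, between $p^t_1$ and $(\Delta\otimes1)p^s$. We obtain
\[
0=\Bigl(\frac st-\frac ts-t+\frac1t+s-\frac1s\Bigr)\varphi p^s=\frac{(s-t)(s+1)(t+1)}{st}\,\varphi p^s .
\]
Hence $\varphi p^s=0$, and $p^t_1H_2p^s_1=(1\otimes1\otimes m)(\varphi p^s\otimes1)=0$. Reversing all compositions gives the remaining assertions.
\end{proof}

Let $\chi$ be the character $\sigma_i\mapsto t$ of the braid group algebra, and let $Z_k$ be the full twist on $k$ strands. Put $\Omega=\sigma_1\sigma_2^2\sigma_1$, the double braiding of $P$ with $P\otimes P$. Then $Z_3=\Omega\sigma_2^2=\sigma_1^2\sigma_2\sigma_1^2\sigma_2$.

\begin{theorem}\label{th:cartan}
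Let $P$ be admissible. There are elements $\pi_k$ of the braid group algebras, with $\chi(\pi_k)=1$, which satisfy $\sigma_i\pi_k=\pi_k\sigma_i=t\pi_k$ on $P^{\otimes k}$ for all $i<k$. Moreover $\pi_{k+1}$ is the product of $\pi_k$ and a polynomial in $Z_{k+1}$.
\end{theorem}

\begin{proof}
Take $\pi_1=1$ and $\pi_2=p^t$, and suppose $\pi_k$ is given. Order the roots of $\sigma$ as they were listed. For a root $\mu$, let $\equiv$ denote congruence modulo sums of morphisms $\pi_kp_k^{\mu'}g$, where $\mu'$ comes after $\mu$ and $g$ is arbitrary. We shall find polynomials $G_{\mu,k}$ such that
\begin{equation}\label{eq:filt}
\pi_kp^\mu_k\,G_{\mu,k}(Z_{k+1})\equiv0 .
\end{equation}
For $k=1$ take $x-\mu^2$.

Leave aside the root $\lambda$ of an exceptional object. We claim that, on three strands,
\begin{equation}\label{eq:three}
p^t_1p^\mu_2\Omega\equiv c_\mu\,p^t_1p^\mu_2,
\end{equation}
where $c_t=t^4$, $c_{-1}=t^3$, $c_s=t^2$, $c_\xi=t$ and $c_{z^6}=1$. For $\mu=t$ this holds because $p^t_1\sigma_i\equiv tp^t_1$ for $i=1,2$. For $\xi$ and $z^6$ it is naturality of the braiding. For $\mu=-1,s$, put $x^\pm=p^t_1\sigma_2^{\pm1}p^\mu_1$. Then
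\[
x^+=t^{-1}p^t_1p^\mu_2\sigma_1\sigma_2,\qquad Z_3x^-=t^2\mu^2x^+ .
\]
If $\mu=-1$, then $x^+\equiv tx^-$, since $\sigma-t\sigma^{-1}-(t-1)=\sigma^{-1}R$. If $\mu=s$, then $x^+\equiv x^-$ by \eqref{eq:K}. The claim follows because $Z_3$ is central.

Now $Z_{k+1}$ is the product of $Z_{k-1}\sigma_k^2$ and $k-1$ conjugates of $\Omega$. Here $\Omega$ acts on the last three strands, and the conjugating braids act on the first $k-1$. Such braids commute with $p^\mu_k$ and act on $\pi_k$ through $\chi$. So \eqref{eq:three} gives \eqref{eq:filt} with
\[
G_{\mu,k}(x)=x-\chi(Z_{k-1})\mu^2c_\mu^{k-1}.
\]
For the root $\lambda$ take $G_{\lambda,k}(x)=G_{t,k-1}(\lambda^{-2}x)\,G_{-1,k-1}(\lambda^{-2}x)$. We have $Z_{k+1}(1\otimes\Delta)=\lambda^2(1\otimes\Delta)Z_k$ and $\pi_k(1\otimes\Delta)=\pi_k(1\otimes\Delta)\pi_{k-1}$. By \eqref{eq:filt} for $k-1$, the morphism $\pi_kI_kG_{\lambda,k}(Z_{k+1})$ is thus a sum of terms $\pi_k(1\otimes\varphi p^\mu)g$ with $\mu\in\{s,\lambda,z^6\}$. These factor through $\pi_kE_k$ by Lemma \ref{le:phi}.

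Let $G=\prod_{\mu\ne t}G_{\mu,k}$. By \eqref{eq:filt}, $\pi_kG(Z_{k+1})p^\mu_k=0$ for all $\mu\ne t$. No root of $G$ equals $\chi(Z_{k+1})=\chi(Z_{k-1})t^{4k-2}$. So
\[
\pi_{k+1}=\pi_kG(Z_{k+1})/G(\chi(Z_{k+1}))
\]
satisfies $\pi_{k+1}\sigma_i=t\pi_{k+1}$ for $i\le k$. The reversed argument has the same polynomial $G$, and gives $\sigma_i\pi_{k+1}=t\pi_{k+1}$.
\end{proof}

The $\pi_k$ are idempotents. Their images $Y_k$ are the \emph{Cartan powers} of $P$, with $Y_0=\one$. We use them to build a graded monoidal category $\cH$, with the objects of $\cC$ and with morphisms
\[
\cH_k(M,M')=\Hom(Y_k\otimes M,\,Y_k\otimes M')
\]
in degree $k$. Let $f$ and $g$ have degrees $l$ and $k$, with $f\in\cH_l(M,M')$, and write $\pi=\pi_{k+l}$. Composition and tensor product are
\begin{align*}
f*g&=t^{-kl}\,\pi(1_{Y_k}\otimes f)(c_{Y_l,Y_k}\otimes1)(1_{Y_l}\otimes g)\pi,\\
f\boxtimes g&=\pi(1\otimes c_{M',Y_k}\otimes1)(f\otimes g)(1\otimes c_{Y_k,M}\otimes1)\pi .
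\end{align*}
In a diagram, incoming strands $Y$ pass over everything and outgoing ones pass under everything. Inner projectors therefore slide into the outer ones, and associativity and functoriality follow by isotopy. Since $\pi$ absorbs a crossing of $Y_k$ and $Y_l$ as the scalar $t^{kl}$, naturality of $c$ turns both $(f\boxtimes1)*(1\boxtimes g)$ and $(1\boxtimes g)*(f\boxtimes1)$ into $f\boxtimes g$. The degree zero part of $\cH$ is $\cC$.

Let $u=1_P\in\cH_1(\one,\one)$. On each object we have the central endomorphisms $u_L=u\boxtimes1$ and $u_R=1\boxtimes u$. In $\cH_1(P,P)=\End(P\otimes P)$ they are $u_L=1$ and $u_R=\sigma^2$. For $f,g\in\FF[\sigma]$ and $\pi=p^t_1$,
\begin{equation}\label{eq:star}
f*g=t^{-1}\pi f_2\sigma_1g_2\pi,\qquad u_L*g=\pi g_2\pi,\qquad u_R*g=t^{-2}\pi\Omega g_2\pi .
\end{equation}
The braid relation and \eqref{eq:K} give
\begin{equation}\label{eq:star2}
u_R*\sigma=t^2u_L*\sigma,\qquad p^\mu*\sigma=0\ \ (\mu\neq t),\qquad(\sigma\Theta)*p^s=0 .
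\end{equation}
The power $u_R^k$ is the double braiding $J_k$ on $Y_k\otimes P$, which equals $Z_{k+1}/\chi(Z_k)$ there. By the hexagon identity,
\begin{equation}\label{eq:J}
J_k\,(u_L^{k-j}*f)=u_R^{k-j}*(J_jf)\qquad\text{for }f\in\cH_j(P,P).
\end{equation}

For a quartic object define $\varepsilon_0,\dots,\varepsilon_3\in\FF[\sigma]$ by
\[
\varepsilon_0=\frac\sigma t,\qquad \varepsilon_3=\frac{td}{\alpha}\,p^\xi,\qquad R=(1-t)\varepsilon_2+(t^{-1}-t)\varepsilon_3,\qquad\sum_j\varepsilon_j=1 .
\]
For a cubic object use the same formulas with $\varepsilon_3=0$. Then $\sigma^2=\sum_jt^{2-j}\varepsilon_j$. Put $d_j=\tr\varepsilon_j\in\FF$, and let $\varepsilon_j(\mu)$ be the value of the polynomial $\varepsilon_j$ at the root $\mu$.

\begin{theorem}\label{th:short}
Let $P$ be cubic or quartic. Then $u_R*\varepsilon_j=t^{2-j}u_L*\varepsilon_j$ for all $j$. For $k\ge1$ we have $\tr\pi_{k+1}=r_k\pi_k$, where
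\begin{equation}\label{eq:rk}
x_0r_k=\sum_{j=0}^nx_jd_j,\qquad x_0=\frac{t^{k+1}-1}{t-1},\quad x_1=1,\quad x_2=\frac{1-s}{t^k-s}.
\end{equation}
In the quartic case, $x_3$ is determined by the case $\mu=\xi$ of
\begin{equation}\label{eq:x}
\sum_jx_j\,\varepsilon_j(\mu)\bigl(\mu^2-t^{2+j(k-1)}\bigr)=0 .
\end{equation}
\end{theorem}

\begin{proof}
The first assertion holds for $j=0$ by \eqref{eq:star2}, and for $j=3$ by \eqref{eq:star}. In the quartic case $L$ is invertible, so Lemma \ref{le:schur} shows that $p^\xi_2\sigma_1p^\xi_2$ is a multiple of $p^\xi_2$. Taking traces, the multiple is $\alpha/d$. Thus $\varepsilon_3*\varepsilon_3=u_L*\varepsilon_3$. Together with $\varepsilon_3*\sigma=0$ and $\varepsilon_3*\sigma^2=t^{-1}u_L*\varepsilon_3$, this gives $\varepsilon_3*\varepsilon_2=0$.

In both cases $\sigma\Theta=u_R-u_L+(1-t^{-1})\varepsilon_3$. Under $*$ this element annihilates $p^s$ and $\varepsilon_3$, hence also $\varepsilon_2$. So $(u_R-u_L)*\varepsilon_2=0$. The case $j=1$ now follows from $u_R*1=u_L*\sigma^2$.

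The values of $(\varepsilon_0,\varepsilon_1,\varepsilon_2)$ at $t$, $-1$ and $s$ are
\[
(1,0,0),\qquad(-t^{-1},\,1+t^{-1},\,0),\qquad
\Bigl(\frac st,\ \frac{(t-s)(1+ts)}{t(1-t)},\ \frac{(s-t)(s+1)}{1-t}\Bigr).
\]
Substitution shows that \eqref{eq:x} holds at these roots too. So $f=\sum x_j\varepsilon_j$ satisfies $\sigma^2f=\sum x_jt^{2+j(k-1)}\varepsilon_j$. By \eqref{eq:J}, $J_k$ multiplies $u_L^{k-1}*f=\pi_kf_k\pi_k$ by $t^{2k}=\chi(J_k)$. Theorem \ref{th:cartan} now gives $\pi_kf_k\pi_k=\pi_{k+1}f_k\pi_k=x_0\pi_{k+1}$. Take the partial trace.
\end{proof}

For an exceptional object, regard $\Delta$ and $m$ as elements of $\cH_1(\one,X)$ and $\cH_1(X,\one)$. Put $T=\Delta*m=t^{-1}\varphi\sigma\varphi^*$, and let $\cF\subset\cH_2(X,X)$ be the span of $T$, $u_L*I$ and $u_L*E$.

\begin{theorem}\label{th:exc}
Let $X$ be exceptional. Then
\begin{gather*}
(u_R-t^{-2}u_L)*E=0,\qquad (u_R-u_L)*T=0,\qquad T*T=\lambda^{-1}\eta\,u_L^2*T,\\
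(u_R-t^{-1}u_L)*I\in\FF T+\FF\,u_L*E,\qquad(u_R-u_L)*p^s\in\cF .
\end{gather*}
Moreover $\pi_k\neq0$ for all $k$.
\end{theorem}

\begin{proof}
The first formula comes from \eqref{eq:star}. The second holds because $T$ factors through $\one$. For the third, use the isotopy
\begin{equation}\label{eq:tree}
(1\otimes m)\sigma_1(1\otimes\Delta)=\lambda^{-1}H\sigma,
\end{equation}
which gives $m*\Delta=\lambda^{-1}\eta\,u^2$. It also gives $\tr T=\lambda^{-1}\eta\,\pi_2$.

We have $u_L*I=\varphi\varphi^*$ and $u_R*I=t^{-2}\varphi\sigma^2\varphi^*$. By Lemma \ref{le:phi}, $\varphi R\,\FF[\sigma]\varphi^*\subset\FF\,u_L*E$. Since $\sigma^2=R+(t-1)\sigma+t$, we get the fourth formula and also $\varphi\FF[\sigma]\varphi^*\subset\cF$.

By \eqref{eq:star2}, $(u_R-u_L)*p^s=-(\lambda I+bz^6E)*p^s$. For the fifth formula it is thus enough that $I*f$ and $E*f$ lie in $\cF$ for $f=1,\sigma,\sigma^2,I,E$. The first three cases are already known. The last two follow from Lemma \ref{le:phi}, from \eqref{eq:tree}, and from
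\begin{gather*}
(1\otimes m)\sigma_1(1\otimes\cup)=\lambda^{-1}\Delta,\qquad(1\otimes\cap)\sigma_1(1\otimes\Delta)=\lambda^{-1}m,\\
(1\otimes\cap)\sigma_1(1\otimes\cup)=z^{-6}.
\end{gather*}

Put $\cE_1=\FF[\sigma]$ and $\cE_k=u_L^{k-1}*\FF[\sigma]+u_L^{k-2}*\cF$ for $k\geq2$. The elements $1,\sigma,p^s,I,E$ span $\FF[\sigma]$, so we have shown that $u_R*\cE_k\subset\cE_{k+1}$. Also $J_2T\in\varphi\FF[\sigma]\varphi^*$. By \eqref{eq:J}, $\cE_k$ is stable under multiplication by $J_k$. It contains $\pi_k$, hence $\pi_{k+1}$. Each spanning element of $\cE_k$ has partial trace in $\FF\pi_k$, so $\tr\pi_{k+1}=r_k\pi_k$ with $r_k\in\FF$.

This calculation expresses $r_k$ as a rational function of $t,s$ which does not depend on $\cC$. Apart from the denominators in the defining relations, we have divided only by monomials, $d_X$, $\beta$, differences of roots of $\sigma$, and the numbers $G(\chi(Z_{j+1}))$. None of these vanishes at $(t,s)=(q^2,q^{-12})$. So the same calculation applies to the adjoint module $V(\theta)$ of $U_q(\mathsf E_8)$.

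There $Y_k=V(k\theta)$. Indeed all $\sigma_i$ act as $t$ on this constituent of $V(\theta)^{\otimes k}$, while every other constituent has a smaller Casimir eigenvalue and hence a different eigenvalue of $Z_k$. So $r_k$ specializes to $\dim_qV((k+1)\theta)/\dim_qV(k\theta)\neq0$. Therefore $r_k\neq0$, and every $Y_k$ has nonzero dimension.
\end{proof}

\section{Categories with prescribed decomposition}

We now split off a highest weight line by inverting $u$. Replace $\cC$ by its full subcategory of summands of sums of tensor words in $P$ and $P^*$. A \emph{block} of a morphism is one of its components with respect to the decompositions below.

\begin{theorem}\label{th:restrict}
Let $P$ be admissible, with $\pi_k\neq0$ for all $k$. There is a nonzero, additive, idempotent complete, braided pivotal category $\cC'$, graded by an integer called the weight, and a pivotal monoidal functor $\cC\to\cC'$, with the following properties.
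\begin{enumerate}
\item In $\cC'$ we have $P=P_0\oplus\dots\oplus P_n$, where $P_j$ has weight $2-j$. The object $\ell=P_0$ is invertible, of dimension $\alpha/t$. If $P$ is cubic or quartic, then $\dim P_j=d_j$.
\item For objects $M,Z$ of $\cC$, the morphisms $c_{M,Z}^{\pm1}$ do not lower the weight of $M$. The braiding $c'$ of $\cC'$ is the part of $c_{M,Z}$ which preserves that weight.
\item $\sigma=t$ on $\ell\otimes\ell$, and $R=0$ on $P_i\otimes P_j$ for $i+j\le1$. The block of $\sigma^2$ from $\ell\otimes P_j$ to itself is $t^{2-j}$, and this is the double braiding of $\ell$ and $P_j$ in $\cC'$.
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{The category.} We have $(u_R-tu_L)*1=u_L*(R+(t-1)\sigma)$. With \eqref{eq:star2} and Theorems \ref{th:short} and \ref{th:exc}, this shows that a product of factors $u_R-t^iu_L$ annihilates $\FF[\sigma]$. In particular it annihilates both $u_L$ and $u_R$ on $P$. Transposition exchanges $u_L$ and $u_R$, so a similar product annihilates both on $P^*$.

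Consequently, once the central element $u_L$ is inverted, so is every $1_M\boxtimes u\boxtimes1_{M'}$, and the localization is monoidal. It is nonzero because $u^k=1_{Y_k}\ne0$. We work in its degree zero part, and return to the usual notation for composition and tensor product. For $f$ of degree $k$ write $f^\flat=f/u_L^k$. Then $K=u_R^\flat$ is a monoidal natural automorphism of the identity functor.

On $P$ it satisfies $\prod_{j=0}^n(K-t^{2-j})=0$, except that the root $1$ might be repeated when $P$ is exceptional. In that case let $e_2$ be the generalized eigenprojector for this root. Since
\[
R^\flat=K-t-(t-1)\sigma^\flat\qquad\text{and}\qquad K\sigma^\flat=t^2\sigma^\flat,
\]
Theorem \ref{th:exc} gives $(K-1)(K-t)e_2=\kappa T^\flat$ for some $\kappa\in\FF$. Multiplying by $T^\flat$ yields $\kappa\eta T^\flat=0$. As $\eta\neq0$, the root is simple.

Let $e_j$ be the eigenprojector of $K$ on $P$ for $t^{2-j}$. By Theorems \ref{th:short} and \ref{th:exc},
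\begin{equation}\label{eq:low}
(fR)^\flat e_j=0\qquad\text{for } f\in\FF[\sigma],\ j\le1 .
\end{equation}
It follows that $\sigma^\flat=te_0$ and $R^\flat=(K-t)(1-e_0)$. For cubic and quartic objects, $e_j=\varepsilon_j^\flat$.

Let $\cC'$ be the idempotent completion of the linear monoidal subcategory generated by $\cC$ and $K$. Weight $i$ means $K=t^i$. Both transposes of $K$ are $K^{-1}$, so $\cC'$ is pivotal. Since $\tr f^\flat=\tr f$ for $f\in\FF[\sigma]$, the dimensions in (1) are correct. As $\dim\ell\ne0$, tensoring on the right with $\ell$ is faithful.

\emph{The line $\ell$.} Let $g=c_{P,Z}*(\sigma\boxtimes1_Z)\in\cH_1(P\otimes Z,Z\otimes P)$. The braid identity
\[
(\sigma_2\sigma_3\sigma_2)\,\sigma_1\sigma_3\sigma_2=\sigma_2^2\,\sigma_1\sigma_3\sigma_2\,\sigma_1,
\]
placed between two projectors $p^t_1$, says that $(1_Z\boxtimes\sigma)*g=t\,(1_Z\boxtimes u\boxtimes1_P)*g$. Thus $c_{P,Z}$ maps $\ell\otimes Z$ into $Z\otimes\ell$. Now $c_{P,Z}^{-1}$ is obtained from $c_{P,Z^*}$ by bending the strand $Z$, so it maps $Z\otimes\ell$ into $\ell\otimes Z$. Hence $c_{P,Z}$ restricts to an isomorphism $\ell\otimes Z\to Z\otimes\ell$. By conservation of weight, $\sigma$ restricts to isomorphisms $\ell\otimes P_j\to P_j\otimes\ell$.

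For $f\in\FF[\sigma]$ we have
\begin{equation}\label{eq:flat}
(e_0\otimes1)f(e_0\otimes1)=e_0\otimes f^\flat .
\end{equation}
Indeed, by the definitions of $*$ and $\boxtimes$ and the equality $Ke_0=t^2e_0$, both sides equal $t^{-3}(p^t_1\sigma_2\sigma_1f_3\sigma_2p^t_1)^\flat$. This gives $\sigma=t$ on $\ell\otimes\ell$ and the stated block of $\sigma^2$. It also shows that $R$ is split injective on $\ell\otimes P_j$ for $j\ge2$.

By \eqref{eq:low} and \eqref{eq:flat}, $R$ maps $\ell\otimes P_1$ into $P_1\otimes\ell$. Then $\sigma^{-1}R$ maps $\ell\otimes P_1$ to itself, and vanishes there by the same two equations. Conjugating by $\sigma$, we see that $R$ is zero on $P_j\otimes\ell$ for $j\le1$ and split injective on it for $j\geq2$.

\emph{Triangularity.} The morphism $R$ commutes with $c_{P\otimes P,Z}$. Restrict this identity to $(P_0\oplus P_1)\otimes\ell\otimes Z$, and cancel the isomorphism $\ell\otimes Z\to Z\otimes\ell$. It follows that $(1_Z\otimes R)(c_{P,Z}\otimes1_\ell)$ vanishes on $(P_0\oplus P_1)\otimes Z\otimes\ell$. Together with the preceding step, this shows that the block
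\begin{equation}\label{eq:block}
P_i\otimes Z\longrightarrow Z\otimes P_j\qquad(j>i)
\end{equation}
of $c_{P,Z}$ vanishes whenever $i\le1$. This covers all cases if $n=2$.

Otherwise $P\cong L\otimes P^*$, where $L$ is invertible of weight $4-n$, and $L=\one$ for $n=4$. So $P_j\cong L\otimes P_{n-j}^*$. The transpose of $c_{P,Z}$ is $c_{P^*,Z^*}$, and therefore \eqref{eq:block} also vanishes whenever $j\ge n-1$. This covers all cases for $n\le4$. Transposing, bending and tensoring give the first sentence of (2).

The diagonal parts $c'$ are consequently invertible, and satisfy the hexagon identities. They are natural for morphisms of $\cC$, which preserve weights, and for $K$. So they form a braiding on $\cC'$. Finally $c'_{\ell,\ell}=t$. Bending a strand shows that the coevaluation $\one\to\ell\otimes\ell^*$ is split surjective. It is split injective because $\dim\ell\ne0$, so $\ell$ is invertible.
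\end{proof}

The next result is our form of the cross product in \eqref{eq:BE}. We write $\sigma'=c'_{P_1,P_1}$, and use primes for other quantities attached to $P_1$.

\begin{theorem}\label{th:cross}
In the situation of Theorem \ref{th:restrict}, let $N$ be the weight $2$ part of $\im R$.
\begin{enumerate}
\item The image of $R(\sigma')$ is a summand $N'$ of $P_1\otimes P_1$, and
\[
N'\cong N\cong\ell\otimes P_2 .
\]
The first isomorphism carries $\sigma'$ to $t\sigma$. Also $\tr\sigma'=\alpha/t$.
\item If $P$ is cubic or quartic and $d_1\ne0$, then $P_1$ is cubic with parameters $(t,ts)$, and
\[
d_2'=\frac{R(ts)}{1-t}\cdot\frac{d_0d_2}{d_1}.
\]
\item If $P=X$ is exceptional, then $X_1$ is quartic with parameters $(t,z)$. The dimensions $\delta_j=\dim X_j$ have sum $d_X$, and
\[
\delta_0=\delta_4^{-1}=\frac1{tz^6},\qquad\delta_1=\delta_0\delta_3,\qquad
\delta_3=\frac{\lambda\beta(\lambda-1)(1+t\lambda)}{(1-t^{-1})R(\lambda)} .
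\]
The eigenobjects of $\sigma'$ for $t\lambda$ and $z$ have dimensions $\delta_0$ and $\delta_0(\delta_2-1)$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) Index the summands $P_i\otimes P_{2-i}$ of weight $2$ by $i=0,1,2$. Let $f_{[ij]}$ be the block of $f$ from summand $j$ to summand $i$. By triangularity, $\sigma_{[ij]}=0$ for $i+j<2$ and $(\sigma^{-1})_{[ij]}=0$ for $i+j>2$, while $(\sigma^{\pm1})_{[11]}=\sigma'^{\pm1}$. Let $\iota_i$ and $\rho_i$ be the components of the inclusion of $N$ and of the spectral projection onto $N$. Put $\tau=\sigma|_N$ and $\hat R(x)=R(x)/x=x-tx^{-1}-(t-1)$. Then
\begin{equation}\label{eq:Rhat}
\hat R(\sigma')=\iota_1\hat R(\tau)\rho_1,\qquad\sigma_{[12]}=\iota_1\hat R(\tau)\rho_2,\qquad\sigma_{[21]}=\iota_2\hat R(\tau)\rho_1 .
\end{equation}
In weight $3$ we have $\hat R(\sigma)=0$, so the block of $\sigma$ from $P_1\otimes\ell$ to itself is $t-1$. Taking the partial trace on $P_1$ gives $\alpha=\tr\sigma'+(t-1)\alpha/t$, that is, $\tr\sigma'=\alpha/t$.

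The braid $\sigma_1\sigma_2$ maps $N\otimes\ell$ into $P\otimes\im R$, and $\im R$ has no part of weight $3$. So its component in $P_1\otimes P_1\otimes\ell$ vanishes. This says that
\[
(t-1)\sigma'\iota_1+t\,\sigma_{[12]}\iota_2=0 .
\]
On the other hand $\sigma'\iota_1+\sigma_{[12]}\iota_2=\iota_1\tau$. Therefore $\sigma'\iota_1=t\iota_1\tau$. Reversing compositions gives $\rho_1\sigma'=t\tau\rho_1$.

Put $\Gamma_i=\rho_i\iota_i$, so that $\Gamma_0+\Gamma_1+\Gamma_2=1$ and $\Gamma_1$ commutes with $\tau$. We have $\iota_0\tau=\sigma_{[02]}\iota_2$ and $\tau\rho_0=\rho_2\sigma_{[20]}$. The blocks $\sigma_{[02]}$ and $\sigma_{[20]}$ are mutually inverse by Theorem \ref{th:restrict}(3). Hence $\Gamma_2=\tau\Gamma_0\tau$. No two eigenvalues of $\tau$ have product $-1$, so $\Gamma_0$ also commutes with $\tau$, and $\Gamma_1=1-(1+\tau^2)\Gamma_0$.

Let $A=(1-t)/R(\tau)$, and note that
\[
1-(1+\tau^2)A=\frac{(\tau-1)(1+t\tau)}{R(\tau)}=\frac{\hat R(t\tau)}{\hat R(\tau)} .
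\]
By \eqref{eq:flat}, $\iota_0R(\tau)\rho_0=1-t$, whence $\Gamma_0(\Gamma_0-A)=0$. Composing the first equation of \eqref{eq:Rhat} with $\rho_1$ and $\iota_1$ gives $\Gamma_1\hat R(t\tau)=\Gamma_1^2\hat R(\tau)$, that is, $\Gamma_1(\Gamma_0-A)=0$. Together these imply
\begin{equation}\label{eq:Gamma}
\Gamma_0=A,\qquad\Gamma_1=(\tau-1)(1+t\tau)/R(\tau).
\end{equation}
Both are invertible. So $\iota_0$ is an isomorphism and $\iota_1$ is split injective, and (1) follows from \eqref{eq:Rhat}.

(2) Relation \eqref{eq:K} descends for all three kinds of object. Extend $p'^t$ by zero to $P\otimes P$. By \eqref{eq:Rhat} we have $p'^t\sigma=\sigma p'^t=tp'^t$, so $p'^t=p'^tp^t=p^tp'^t$. Compose the first equation of \eqref{eq:K} with $p'^t\otimes e_1$ on the left, and with the inclusion of $N\otimes P_1$ on the right. Since $\Theta_2$ does not touch the first factor, only $\iota_1$ contributes. This argument and its reverse give
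\begin{equation}\label{eq:K'}
p'^t_1\,(\Theta_{[11]})_2\,p'^{ts}_1=0=p'^{ts}_1\,(\Theta_{[11]})_2\,p'^t_1 .
\end{equation}
For cubic or quartic $P$ we have $\tau=s$ and $\Theta_{[11]}=\sigma'-\sigma'^{-1}$, because $L$ has weight $1$. By (1) and Lemma \ref{le:schur}, $\tr p'^{ts}=d_0d_2/d_1$. Since $1,\sigma',p'^{ts}$ span $\FF[\sigma']$, this proves (2).

(3) Here $\tau$ has roots $s$ and $\lambda$, and its $\lambda$-eigenobject is a copy of $X_0=\ell$. So $\sigma'$ has roots $t,-1,z$ and $\xi=t\lambda=-tz^3$. The object $\im p'^\xi\cong\ell$ is invertible, and its double braiding with $X_1$ is $t$. By \eqref{eq:Gamma},
\[
I_{[11]}=\beta'p'^\xi,\qquad\text{where }\beta'=\beta(\lambda-1)(1+t\lambda)/R(\lambda).
\]
Multiply \eqref{eq:cross} by $\sigma$, and take the block from $X_0\otimes X_3$ to itself. The blocks of $\sigma$ and $E$ are zero. So is that of $\sigma H$, since $H$ could map $X_0\otimes X_3$ to $X_3\otimes X_0$ only through an edge of weight $\pm3$. Thus the block of $I$ is the scalar $\zeta=(1-t^{-1})/\lambda$.

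Consider $\psi=m(e_0\otimes e_3)\Delta\in\End(X_1)$. By what we have just shown, $\psi/\zeta$ is an idempotent with image $X_0\otimes X_3$. Rotating the two vertices shows that $\psi=\tr I_{[11]}$. Comparing traces gives $\zeta\delta_0\delta_3=\beta'\delta_0$, which is the stated value of $\delta_3$. So $\psi/\zeta$ has invertible trace, and Lemma \ref{le:schur} forces $\psi/\zeta=1$. Hence
\[
X_1\cong\ell\otimes X_3\cong\ell\otimes X_1^* .
\]
As $X_4\cong\ell^*$, all the dimension formulas follow. Lemma \ref{le:schur} then shows that the partial traces of $\FF[\sigma']$ are scalars in $\FF$. Finally
\[
\Theta_{[11]}=\sigma'-\sigma'^{-1}+\beta'p'^\xi,\qquad \beta'=\zeta\delta_3=\frac{(t-1)\delta_1}{\xi\tr\sigma'},
\]
so \eqref{eq:K'} is the relation required of a quartic object.
\end{proof}

A cubic object which arises from another cubic object satisfies an extra relation.

\begin{corollary}\label{co:vanish}
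If $P$ is cubic in Theorem \ref{th:cross}, then every $f\in\End(P_1^{\otimes3})$ with $\sigma'_1f=\sigma'_2f=tsf$ is zero.
\end{corollary}

\begin{proof}
On $(P_1\otimes P_2)\oplus(P_2\otimes P_1)$, the morphism $\sigma$ has a matrix $\left(\begin{smallmatrix}0&g\\g'&g''\end{smallmatrix}\right)$. Here $Q=gg'$ is the double braiding of $P_1$ and $P_2$ in $\cC'$. The upper left entries of $1,\sigma,\dots,\sigma^4$ are
\[
1,\quad0,\quad Q,\quad M,\quad Q^2+MQ^{-1}M,\qquad\text{where } M=gg''g' .
\]
Write the cubic relation as $\sigma^3=a_1\sigma^2-a_2\sigma+a_3$. It gives $M=a_1Q+a_3$ and $Q^2+MQ^{-1}M=a_1M-a_2Q$. Hence
\[
0=Q^3+a_2Q^2+a_1a_3Q+a_3^2=(Q-t)(Q-s)(Q+ts).
\]
The morphism $f$ factors through $P_1\otimes N'$, and $N'\cong\ell\otimes P_2$. So the double braiding $\Omega'$ on this summand has roots $t^2$, $ts$ and $-t^2s$. But $\Omega'f=(ts)^4f$.
\end{proof}

\section{The quantum exceptional series}

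\begin{theorem}\label{th:main}
If $t$ and $s$ are algebraically independent over $\QQ$, then no nonzero $\FF$-linear ribbon category contains an exceptional object.
\end{theorem}

\begin{proof}
Suppose that $X$ is exceptional. We may pass to the additive and idempotent completion.

We shall have to check that certain elements of $\QQ(t,s)$ are nonzero. Embed this field in $\QQ(a)((\hbar))$, where $a$ is an indeterminate, by
\[
t=e^{2\hbar},\qquad s=e^{-(a+4)\hbar}.
\]
Write $f\to f_0$ if $f$ is a power series in $\hbar$ with constant term $f_0$. We take limits of scalars only, never of morphisms.

If a cubic or quartic object has parameters $(t,e^{-\nu\hbar})$, then in \eqref{eq:rk}
\begin{equation}\label{eq:xlim}
x_0\to k+1,\qquad x_2\to\frac{\nu}{2k+\nu}.
\end{equation}
For every object below $\alpha$ is a monomial in $t,s$, so that $\alpha\to1$ and $d_0\to1$.

\smallskip
\emph{The object $W$.} By Theorems \ref{th:exc}, \ref{th:restrict} and \ref{th:cross}(3), $W=X_1$ is a quartic object of a nonzero category, with $\nu=a+2$. We have
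\[
\beta/\hbar\to-12(a+2),\qquad d_X\to\frac{2(3a+7)(5a+8)}{a+4}.
\]
It follows that $\delta_0,\delta_4\to1$, that $\delta_1,\delta_3\to6a+8$, and that
\[
\delta_2-1\to\frac{3(2a+3)(3a+4)}{a+4}.
\]
For $W$ we have $d_3\to1$, as well as $R(z)/(1-t)\to a+4$ and $R(\xi)/(1-t)\to3a+4$. The definition of $\varepsilon_2$ therefore gives
\[
d_2\to\frac{3(2a+3)(3a+4)+(3a+4)}{6a+8}-2=3a+3,
\]
and so $d_1\to3a+3$. Thus $W$ has the shape $1+(3a+3)+(3a+3)+1$ prescribed by \eqref{eq:BE}.

Next,
\[
\bigl(\varepsilon_0(\xi),\dots,\varepsilon_3(\xi)\bigr)\to\bigl(-1,\ 3a+6,\ -3(3a+4),\ 2(3a+4)\bigr),
\]
and $\xi^2=e^{-2(3a+4)\hbar}$. Dividing \eqref{eq:x} by $\hbar$, we find
\[
x_3\to\frac{(a+1)(a+2)}{(2k+a+2)(k+a+1)} .
\]
The limit of every term on the right of \eqref{eq:rk} is positive at $a=8$. Hence all $r_k$ are nonzero, and so are all Cartan powers of $W$.

\smallskip
\emph{The objects $B$, $S$ and $U$.} We now apply Theorems \ref{th:restrict} and \ref{th:cross}(2) three times, and obtain cubic objects $B=W_1$, $S=B_1$ and $U=S_1$. At each step $\nu$ drops by $2$. In the limit, the new values of $d$ and $d_2$ are $d_1$ and $\nu d_2/d_1$, and for a cubic object $d_1=d-1-d_2$. The limits are therefore as follows.
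\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{|c||c|c|c|c|}\hline
&\nu&d&d_1&d_2\\\hline
W&a+2&6a+8&3a+3&3a+3\\\hline
B&a&3a+3&2a&a+2\\\hline
S&a-2&2a&(3a-4)/2&(a+2)/2\\\hline
U&a-4&(3a-4)/2&\text{not needed}&(a^2-4)/(3a-4)\\\hline
\end{array}
\]
The entries for $B$ and $S$ are positive at $a=8$. By \eqref{eq:rk} and \eqref{eq:xlim}, these objects have $d_1\neq0$ and all $r_k\ne0$. So each restriction is legitimate, and $U$ lies in a nonzero category.

\smallskip
\emph{The contradiction.} The parameters of $U$ are $(t,\tilde s)$, where $\tilde s=t^4s$. From now on $\sigma,\alpha,d,d_2,\nu$ refer to $U$. Regard $U$ as a cubic object with parameters $(\tilde s,t)$, and mark the resulting quantities with a tilde. Theorem \ref{th:cartan} provides an idempotent $\tilde\pi_3$ on $U^{\otimes3}$ with $\sigma_1\tilde\pi_3=\sigma_2\tilde\pi_3=\tilde s\tilde\pi_3$. By Corollary \ref{co:vanish}, applied to $S$, it is zero.

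On the other hand, its full trace is $\tilde r_2\dim\im p^{\tilde s}$. By Theorem \ref{th:cross}(1), $\dim\im p^{\tilde s}\to(a+2)/2$. From $(\sigma-\tilde s)(\sigma+1)=R+(t-\tilde s)(\sigma+1)$ we get
\[
\tilde d_2=\frac{(1-t)d_2+(t-\tilde s)(\alpha+d)}{1-\tilde s}\ \to\ \frac{(\nu+2)(d+1)-2d_2}{\nu},
\]
where on the right $d$ and $d_2$ stand for their limits. For $k=2$ we have $\tilde x_0\to3$ and $\tilde x_2=(1-t)/(\tilde s^2-t)\to1/(\nu+1)$. So \eqref{eq:rk} gives
\[
3\tilde r_2\ \to\ d+2-\frac{(\nu+2)(d+1)-2d_2}{\nu+1}=\frac{\nu-d+2d_2}{\nu+1}.
\]
By the last row of the table, the full trace of $\tilde\pi_3$ is an element of $\QQ(t,s)$ with limit
\[
\frac{a(a+2)(a-8)}{12(a-3)(3a-4)}\ne0 .
\]
This is impossible in a nonzero category.
\end{proof}

The final expression vanishes at $a=8$, as it should: there the table gives the dimensions $56,27,16,10$ of the example in the introduction.

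\begin{corollary}\label{co:main}
The skein module of closed trivalent ribbon graphs over $\QQ(v,w)$, modulo \eqref{eq:basic} and \eqref{eq:jacobi}, is zero. In particular, the quantum consistency conjecture is false. Moreover, there is a nonzero polynomial $F$ in two variables over $\mathbb Z$ with the following property. Let $t,s$ be elements of any field, with $ts(1-t)(1-s)\Phi\ne0$. If a nonzero ribbon category over that field contains an exceptional object with these parameters, then $F(t,s)=0$.
\end{corollary}

\begin{proof}
Consider the category of trivalent ribbon graphs modulo the relations, over the ring $\Lambda$ obtained from $\mathbb Z[t,s]$ by inverting $ts(1-t)(1-s)\Phi$. By Theorem \ref{th:main} it becomes zero over $\QQ(t,s)$, and hence over $\QQ(v,w)$. So the empty graph is annihilated by a nonzero element of $\Lambda$. Let $F$ be its numerator. Evaluating graphs on an exceptional object gives $F(t,s)1_\one=0$.
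\end{proof}

One would like to know the smallest such $F$. It must vanish on the curve $s=t^{-6}$ of $U_q(\mathsf E_8)$, and on the curves of the other quantum groups in the series. Our argument does not decide whether there are further components.

\end{document}
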